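\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Long swallows and wandering domains]{Zoology along one parameter: long swallows and wandering domains in the quadratic H\'enon family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider analytic one-parameter unfoldings of a dissipative homoclinic tangency, such as the H\'enon family $(x,y)\mapsto(x^2+a-by,x)$ with $b$ fixed and $0<|b|<1$. We prove that every finite composition of real polynomials $x^2+c_i$ is a limit of renormalizations of such a family. Berger's theorem on Milnor's swallows gives two quadratic factors, and uses two parameters and a small Jacobian.

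We also construct infinite chains of folds. Consequently, for every $b$ with $0<|b|<1$, some quadratic H\'enon map of Jacobian $b$ has a wandering domain in $\R^2$ and a wandering Fatou component in $\C^2$.

The proof uses the passage times through a tower of saddle-nodes as additional parameters.
\end{abstract}
\maketitle
\tableofcontents

Each fold of a return map imposes one condition on the parameters. This is why a swallow, where two folds are composed, is drawn in a parameter plane. We show that a single parameter nevertheless suffices for chains of folds of any length, finite or infinite.

The missing parameters come from saddle-nodes. At distance $t$ past a saddle-node bifurcation, orbits need $n\approx\pi/\sqrt t$ iterates to cross the place where the fixed point was. While $t$ varies by $n^{-3}$, their exit point moves by a definite amount. Thus one parameter splits into a discrete one, $t\approx\pi^2/n^2$, and a continuous one, the phase. The phase can create a new saddle-node, and so on. We arrange that many of the discrete parameters act on the same tangency. Together they adjust it to any polynomial accuracy (Theorem~\ref{thC}). For infinite chains we use a swallow to restart this construction at a smaller scale, with the same constants (Proposition~\ref{regen}).

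The other tools are known. Limits of passages through a saddle-node go back to \cite{NPT,La,Do}; see \cite{BSU} for dimension two and \cite{Ep} for towers of such limits. Thickness is due to Newhouse \cite{Ne}. The rescaling of a chain of folds is Berger's multi-renormalization \cite{Be}.

\section{Statement of Theorems \ref{thA} and \ref{thB} on one-parameter families}

\subsection{Topologies}
We write $D(z,r)$ for a disc in $\C$, $\D_r=D(0,r)$ and $\D=\D_1$. Analytic maps are extended to complex domains. Such a map is \emph{real} if it commutes with complex conjugation. Maps are compared in the uniform norm, which controls every $C^r$-norm on a smaller domain. Composition, inversion and the solution of implicit equations are holomorphic operators between the corresponding Banach spaces, once the domains are slightly reduced. We make these reductions without comment. In particular these operators are locally Lipschitz. We write $A\asymp B$ if $|A/B|$ is bounded above and below, and $C$ for constants.

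\subsection{H\'enon-like families and unfoldings}
Put
\[Q_c(x)=x^2+c,\qquad H_c(x,y)=(x^2+y+c,0),\qquad h_{a\,b}(x,y)=(x^2+a-by,x).\]

\begin{defi}
A \emph{$\delta$-H\'enon-like family} is a real holomorphic map $(a,z)\in\D_{10}\times\D_{10}^2\mapsto f_a(z)\in\C^2$ such that each $f_a$ is injective and $\delta$-close to $H_a$.
\end{defi}
For small $b\ne0$, the change $(x,y)\mapsto(x,-by)$ puts $(h_{a\,b})_a$ in this form.

\begin{defi}
A \emph{dissipative unfolding at $a_0$} is a real-analytic one-parameter family of surface diffeomorphisms with the following properties. At $a_0$, a periodic saddle with multipliers satisfying $|\lambda\sigma|<1$ has a quadratic homoclinic tangency. The splitting function $\mu(a)$ of this tangency changes sign at $a_0$.
\end{defi}
Here $\mu(a)$ is the critical value of $x$ along the unstable arc, in coordinates where the stable arc is $\{x=0\}$. We do not ask that $\mu'(a_0)\neq0$, and there is no non-resonance condition.

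\begin{exam}\label{henon}
For every $b$ with $0<|b|<1$, the family $(h_{a\,b})_a$ is a dissipative unfolding at some $a_0$.

Indeed, by Arai and Ishii \cite[Main Theorem, Theorems 5.1 and 5.14]{AI}, the horseshoe parameters with this Jacobian form an open half-line. At its endpoint the entropy is $\log2$, and a stable arc and an unstable arc of fixed points are tangent. These arcs meet twice on the horseshoe side and are disjoint on the other side. The tangency is quadratic \cite{BS}. If $b>0$ it is homoclinic.

If $b<0$ the tangency is between $W^u(p)$ and $W^s(q)$, where $p,q$ are the two fixed points. By \cite{BLS}, $W^u(q)$ meets $W^s(p)$ transversally in $\C^2$, and the intersections are real because the entropy is maximal. By the inclination lemma, arcs of $W^u(q)$ converge in $C^2$ to the given arc of $W^u(p)$, uniformly in $a$. Their splitting functions are analytic and eventually take both signs.
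\end{exam}

The following classical rescaling (see \cite{PT} and \cite[Theorem C]{Be}) reduces everything to H\'enon-like families.

\begin{prop}\label{reduction}
Let $(f_a)$ be a dissipative unfolding at $a_0$ and let $\delta>0$. There are $n$, a real univalent map $c\mapsto a(c)$ with values arbitrarily close to $a_0$, and real charts depending holomorphically on $c$, in which $(f^n_{a(c)})_c$ is $\delta$-H\'enon-like.
\end{prop}
\begin{proof}
We may assume that the saddle is fixed and that near it $f_a$ has the form
\[\bigl(\sigma x(1+O(|x|+|y|)),\ \lambda y(1+O(|x|+|y|))\bigr).\]
Let $(T_1,T_2)$ be an iterate sending a point $(x^\circ,0)$ of the tangency orbit to $(0,y^\circ)$, both close to the saddle. Write the $n$-th local iterate $(x_0,y_0)\mapsto(x_1,y_1)$ in the affine-like form $x_0=A(x_1,y_0)$, $y_1=B(x_1,y_0)$. The sum of $|x|+|y|$ along a local orbit is small. Hence $A\asymp\partial_xA\asymp\sigma^{-n}$ and $B=O(\lambda^n)$ on a fixed complex neighbourhood of $(a_0,x^\circ,y^\circ)$. Put
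\[\Delta(x,\eta)=\bigl(T_1-A(x^*,T_2)\bigr)\bigl(x,B(x,y^*)+\eta\bigr),\]
where $(x^*,y^*)$ is the holomorphic function of $a$ defined implicitly by $\partial_x\Delta(x^*,0)=0$ and $T_2(x^*,B(x^*,y^*))=y^*$. Then $\Delta=\mu_n+q(x-x^*)^2+d\eta+\cdots$, with $q\asymp d\asymp1$ and $\mu_n-\mu\asymp\sigma^{-n}$.

Let $\gamma=\partial_xA(x^*,y^*)/q$ and use the chart $x=x^*+\gamma X$, $y=B(x,y^*)+q\gamma^2Y/d$. The return $(x_1,y_1)$ satisfies
\[A(x_1,T_2)-A(x^*,T_2)=\Delta,\qquad y_1-B(x_1,y^*)=O(\lambda^n\gamma)=o(\gamma^2).\]
So on bounded sets the return map is $H_c+o(1)$, with $c=\mu_n/(q\gamma^2)$.

Since $\mu$ changes sign, $\mu_n$ has a real zero $a_n\ne a_0$, exponentially close to $a_0$. On $D(a_n,|a_n-a_0|/n)$ the functions $q\gamma^2$ and $\mu'$ are constant up to a factor $1+o(1)$. There $\mu'\asymp\sigma^{-n}/(a_n-a_0)$ dominates $(\mu_n-\mu)'=O(n\sigma^{-n})$. Thus $c$ is nearly linear on this disc and covers a disc of radius $\asymp\sigma^n/n$. It has an inverse branch on $\D_{10}$.
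\end{proof}

\subsection{Long swallows}
Milnor \cite{Mi} observed copies of the parameter space of $Q_{c_1}\circ Q_{c_0}$ in the H\'enon parameter plane. Berger \cite[Theorem A]{Be} proved that such a copy exists in wide two-parameter H\'enon-like families with small Jacobian. Gonchenko, Li and Turaev \cite{GLT} obtained this limit, and a three-parameter extension of it, by unfolding a pair of tangencies. Higher degrees appear when the number of parameters is allowed to grow \cite{GTS}, \cite[Theorem D]{Be}. Here the number of parameters is one and the number of folds is arbitrary.

\begin{theorem}[First main result]\label{thA}
Let $(f_a)$ be a dissipative unfolding at $a_0$. For all $N\ge1$, $c_1,\dots,c_{N-1}\in\R$, $R>0$ and $\delta^*>0$ there exist $n\geq1$ and
\begin{itemize}
\item an analytic diffeomorphism $P$ from $[-R,R]$ into $(a_0-\delta^*,a_0+\delta^*)$,
\item an analytic family of charts $(\phi_c)_c$,
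\end{itemize}
such that $(c,x,y)\mapsto\phi_c^{-1}\circ f^n_{P(c)}\circ\phi_c(x,y)$ extends holomorphically to $\D_R^3$ and is $\delta^*$-close there to
\[\bigl(Q_{c_{N-1}}\circ\dots\circ Q_{c_1}\circ Q_c(x),\,0\bigr).\]
\end{theorem}

For $N=2$, every line $\{b=\mathrm{const}\}$ with $0<|b|<1$ thus reproduces every slice $\{c_1=\mathrm{const}\}$ of the swallow, as accurately as desired. Only one coefficient can vary continuously along a line. In contrast, \cite{Be} gives two-dimensional copies, and also covers finite smoothness.

\subsection{Wandering domains}
It was suggested in \cite[\S3]{Be} that infinite chains of folds should produce wandering domains. Such domains were known for suitably perturbed surface maps \cite{CV,KS}. Berger and Biebler \cite{BB} obtained them in five-parameter unfoldings of five tangencies. They deduced wandering Fatou components for H\'enon maps of degree $6$, and noted that degree $5$ is possible. They asked about degree at most $4$, and proposed to combine their method with the parabolic techniques of \cite{ABDPR}.

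\begin{theorem}[Second main result]\label{thB}
Let $(f_a)$ be a dissipative unfolding at $a_0$. There exist $a$ arbitrarily close to $a_0$ and a nonempty connected open set $W$ such that the sets $f_a^n(W)$, $n\ge0$, are pairwise disjoint, stay in a compact set, have diameters tending to $0$, and accumulate at a non-periodic point.
\end{theorem}

\begin{coro}\label{cor}
For every real $b$ with $0<|b|<1$ there is $a\in\R$ such that $h_{a\,b}$ has a wandering Fatou component in $\C^2$ which meets $\R^2$.
\end{coro}

The degree is the smallest possible. The range of $b$ is optimal too, since for $|b|\ge1$ a volume argument excludes wandering components \cite{FM}. The computer-assisted result of \cite{AI} enters only through Example~\ref{henon}, and is not needed for small $b$.

\section{Concepts of leaves, lanes and gates}
From now on $(f_a)$ is a $\delta$-H\'enon-like family, where $\delta$ is a small absolute constant. Other constants may depend on the family, but not on $a$.

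\subsection{Horizontal discs and leaves}
Fix $p\ge1$ and two real inverse branches $\psi_\pm$ of $Q_{-2}^p$ which send $\D_{1.9}$ into $D(\pm\frac12,\frac1{10})$, with $|\psi_\pm'|\le\frac1{10}$. Let $\delta_0$ be small, let $\delta$ be small compared to $\delta_0$, and let $f=f_a$ with $a$ real and $|a+2|\le\delta_0$. The branches persist as maps $A_\pm,B_\pm$ on $\D_{1.8}\times\D_{3\delta_0}$, with $A_\pm$ close to $\psi_\pm$, $B_\pm=O(\delta)$ and
\[f^p(A_\pm(x,y),y)=(x,B_\pm(x,y)).\]

A \emph{horizontal disc} is a real function $\Gamma$ on $\D$ with $|\Gamma|\le\delta_0$. We put $\hat\Gamma(x)=(x,\Gamma(x))$. The equation $\psi(x)=A_\pm(x,\Gamma(\psi(x)))$ defines a univalent map $\psi=\psi_{\pm,\Gamma}:\D_{1.8}\to D(\pm\frac12,\frac18)$. On $\D$ we have $\lambda_0\le|\psi'|\le\frac15$, where $\lambda_0>0$ is absolute. The curve $f^p\circ\hat\Gamma\circ\psi$ is the graph of a horizontal disc $T_\pm\Gamma$. For two discs,
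\begin{equation}\label{J}
T_\pm\Gamma-T_\pm\tilde\Gamma=J\cdot(\Gamma-\tilde\Gamma)\circ\psi_{\pm,\Gamma},\qquad J=\frac{[B]}{1-[A][\tilde\Gamma]},
\end{equation}
where the brackets are divided differences of $B_\pm(x,\cdot)$, $A_\pm(x,\cdot)$ and $\tilde\Gamma$. We take $\delta$ so small that $|J|\le\lambda_0^{20}$.

As $f$ is injective, so is $B_\pm(x,\cdot)$, and $T_+\Gamma-T_-\tilde\Gamma$ does not vanish. By compactness, $|J|$ and $|T_+\Gamma-T_-\tilde\Gamma|$ are bounded below on $\D$. Hence $\log|J|$ and $\log|\psi'|$ are Lipschitz functions of the point and of the discs.

The \emph{leaves} are the limits $\ell_\omega=\lim T_{\omega_1}\cdots T_{\omega_m}0$, for $\omega\in\{+,-\}^{\mathbb N}$. They form a compact set and depend continuously on $a$. Let $\ell_0$ be the leaf fixed by $T_+$. Its graph lies in the unstable manifold of a fixed point of $f^p$ with abscissa in $D(\frac12,\frac18)$. So it contains no periodic point with $|x|\le\frac14$.

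\begin{lemm}\label{leaves}
There is $\kappa\in(0,\frac1{10})$ such that, for every leaf $\ell$ and $0<r\le1$:
\begin{enumerate}
\item For every horizontal disc $\Gamma$ there are $m\ge1$, a real univalent $\psi:\D\to\D_{3/4}$ and a horizontal disc $\Gamma_1$ with $f^{pm}\circ\hat\Gamma\circ\psi=\hat\Gamma_1$, $\psi'\asymp r$ and $\|\Gamma_1-\ell\|\le r^{20}$.
\item There is a leaf $\ell'$ with $4\kappa r\le|\ell'-\ell|\le r$ on $\D$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $\ell=\ell_\omega$.

(1) Take $\Gamma_1=T_{\omega_1}\cdots T_{\omega_m}\Gamma$, and let $\psi$ be the composition of the corresponding branches. The branches and the operators $T_\pm$ are contractions. Summing geometric series, we see that $|\psi'(x)|$ is independent of $x$ and $\Gamma$ up to a bounded factor. So it changes by a bounded factor from $m$ to $m+1$. Take the first $m\ge1$ with $|\psi'(0)|\le r$. Then $\|\Gamma_1-\ell\|\le\lambda_0^{20m}\le r^{20}$.

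(2) Let $\ell^m$ be the leaf obtained by changing $\omega_m$. Apply \eqref{J} $m-1$ times. The same summation gives $|\ell^m-\ell|\asymp j_1\cdots j_{m-1}$ on $\D$. Here $j_i$ is the $i$-th factor $|J|$, evaluated with $x=0$ and with both discs equal to the leaf of the $i$-th shift of $\omega$. The $j_i$ lie in a compact subset of $(0,1)$, so a suitable $m$ exists.
\end{proof}

\subsection{Passage through a saddle-node}
Let $F^*_\tau=(G_\tau,0)$ be a real family of plane maps and put $g_\tau=G_\tau(\cdot,0)$. A \emph{saddle-node} is a real fixed point $x^*$ of $g_0$ at which $g_0'=1$, $g_0''\ne0$ and $\partial_\tau g\ne0$. A real point is \emph{incoming} (resp.\ \emph{outgoing}) if it has a forward (resp.\ real backward) orbit which converges to $x^*$ and contains neither $x^*$ nor a critical point.

Fix an incoming point $x^-$ and an outgoing point $x^+$. We consider holomorphic families $F$ close to $F^*$ on a neighbourhood of the closure of these orbits. We need the classical limit of long iterates together with its first correction.

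\begin{prop}\label{passage}
For $F$ close to $F^*$ and $n$ large there are functions $\rho_{F,n}$ and integers $m_n$ such that, uniformly in $F$ and in $(\tau,z)$ near $(0,(x^-,0))$,
\begin{align*}
\rho_{F,n}(\tau)&=\tau_F+\xi_Fn^{-2}+O(n^{-3}),\\
F^{m_n}_{\rho_{F,n}(\tau)}(z)&=\Psi_F(\Phi_F(z)+\tau)+n^{-2}R_F(\tau,z)+O(n^{-3}).
\end{align*}
All these objects depend holomorphically on $F$ and are real when $F$ is real. For $F=F^*$ we have $\tau_F=0$, $\xi_F\ne0$, $\Phi_F(x^-,0)=0$, $\partial_x\Phi_F(x^-,0)\ne0$, $\Psi_F(0)=(x^+,0)$ and $\Psi_F'(0)\ne0$.
\end{prop}
\begin{proof}
Each step below is holomorphic in $F$ and preserves reality.

\emph{Normal form.} There are local coordinates and a new parameter $t$ in which, with $P=x^2+t$,
\begin{equation}\label{nf}
F_t(x,y)=\bigl(x+Pw(x,t)+O(y),\ \lambda y+O(P^7)\bigr),\qquad w(0,0)=1,
\end{equation}
where $\lambda$ is a function bounded by $\frac14$. Indeed, write $F=(F_1,F_2)$ and straighten the curve $\{F_2=y\}$ to $\{y=0\}$. Weierstrass preparation and a translation give $F_1(x,0)=x+Pw$ with $w\neq0$. Then $P$ divides $F_2(x,0)$. Suppose that $F_2(x,0)=P^jv$. Straightening the graph of $P^j\varphi$ raises $j$ by one, provided that
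\[v+\varphi\,\partial_yF_2=\bigl(1+2x(w+P^{j-1}\varphi\,\partial_yF_1)\bigr)^j\varphi .\]
For $F^*$ the function $\varphi=0$ is a simple root, so this can be solved for nearby $F$. Six such steps and a rescaling give \eqref{nf}.

\emph{An approximating flow.} The operator $\Omega\mapsto\int_x^{x+Pw}\Omega(s,t)\,ds/(s^2+t)$ sends $P^j\varphi$ to $P^j(w_j\varphi+O(P))$, where $w_j=w\int_0^1(1+2sxw)^{j-1}ds$ is a unit. Hence there is $\Omega$ with $\Omega(0,0)=1$ whose image is $1+O(P^7)$.

Fix a small $d>0$ such that, for $F^*$, the point $-d$ is on the orbit of $x^-$. Let $x_t^\pm(r)$ solve $dx/dr=P/\Omega$ with $x_t^\pm(0)=\pm d$. The substitution $x=-\sqrt t\cot(\sqrt t\,\zeta)$ gives $P=t/\sin^2(\sqrt t\,\zeta)$ and $d\zeta/dr=1+O(d)$. Let $K$ be large and let $t$ be complex with $|t|\le4K^{-2}$. Then $|\sqrt t\,\zeta|$ stays below $2.1$. So $x_t^\pm$ is defined and univalent on the $5$-neighbourhood of the segment $[0,\mp K]$, and there $P\asymp(|r|+1/d)^{-2}$.

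Call $(x_t^\pm(r),y)$ a \emph{tame point of time $r$} if $|y|\le|P|^3$. Its image is tame, of time $r+1+O(|P|^7+|y/P|)$, with second coordinate at most $|y|/4+O(|P|^7)$ in modulus. Along an orbit the errors in time add up to $O(d^3)$. We may therefore define
\[\Phi_K(t,z)=\bigl(\text{time of }F_t^K(z)\bigr)-K,\qquad\Psi_K(t,r)=F_t^K(x_t^+(r-K),0),\]
for $z$ near $(-d,0)$ and $|r|\le2$.

\emph{Expansion.} The second coordinate of $F_t^K(z)$ is $O(K^{-14})$, so $\Phi_{K+1}-\Phi_K=O(K^{-12})$. The map $(r,y)\mapsto F_t^K(x_t^+(r-K),y)$ is bounded for $|r|\le3$ and $|y|\le C^{-1}K^{-6}$. By Cauchy's inequality it is $O(K^6)$-Lipschitz on a smaller bidisc. Hence $\Psi_{K+1}-\Psi_K=O(K^{-8})$. By Cauchy's inequality in $t$, each of these two differences has constant term $O(K^{-8})$, linear coefficient $O(K^{-6})$ and remainder $O(K^{-4}|t|^2)$. Summing, we get for $|t|\le3K^{-2}$
\begin{equation}\label{expansion}
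\Phi_K=\Phi+t\dot\Phi+O(K^{-4}),\qquad\Psi_K=\Psi+t\dot\Psi+O(K^{-4}).
\end{equation}
Read in the time coordinate, $\Phi$ and $\Psi$ are $O(d^3)$-close to the identity. So $\partial_x\Phi\neq0$ and $\Psi'\ne0$.

\emph{Matching.} Dividing $\Omega$ by $P$ shows that
\[\theta(t):=\int_{-d}^d\frac{\Omega}{P}\,dx=\frac{\pi\theta_0(t)}{\sqrt t}+\theta_1(t),\]
with $\theta_0,\theta_1$ holomorphic at $0$ and $\theta_0(0)=1$. For $|\tau|\le\frac32$ the equation $2n-\theta(t)=\tau$ has a holomorphic solution $t=\pi^2/(4n^2)+O(n^{-3})$. For this $t$ we have $x_t^-(n+r)=x_t^+(r+\tau-n)$. This is clear for real data and follows in general by analytic continuation. The Lipschitz bound now gives
\[F_t^{2n}(z)=\Psi_n\bigl(t,\Phi_n(t,z)+\tau\bigr)+O(n^{-8}).\]
Insert \eqref{expansion}. For $F^*$, the backward orbit of $x^+$ meets the fundamental domain $\Psi([-\frac12,\frac12])$. It remains to compose on both sides with the coordinate changes and with fixed iterates, which are holomorphic in $t$, and to shift $\Phi$ and $\tau$ by constants.
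\end{proof}

The proposition covers families $g_\tau$ of one variable, through $F_\tau=(g_\tau(x),0)$.

\subsection{Lanes and cascades}
\begin{defi}
A \emph{lane} is a real germ $U_\tau(s)$ at $(0,0)$ with $U_0(0)=0$ and $\partial_\tau U\cdot\partial_sU\ne0$.

A \emph{cascade} is a sequence of real functions $h_m$ on discs $D(u_m,\varrho_m)$. We require that $0<\varrho_m\le|u_m|\to0$, that $u_m$ takes each sign infinitely often, and that
\[h_m(u_m+\varrho_mx)=h_m(u_m)+x^2q_m(x),\qquad h_m(u_m)=o(\varrho_m^2),\]
with $q_m$ uniformly bounded on $\D$ and $\inf q_m(0)>0$.
\end{defi}

A finite list of maps $W_\tau(s)$ is \emph{generated} by $(U,h_1,\dots,h_{m_0})$ if it is obtained from the list $(U)$ by the following operations:
\begin{itemize}
\item adding a member $W'_\tau\circ h_m\circ W_\tau$, or restricting or deleting a member;
\item substituting for $\tau$, in all members, the same real function of $\tau$;
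\item passing to a uniform limit.
\end{itemize}
A member which does not depend on $\tau$ is \emph{frozen}.

\begin{lemm}\label{loop}
Let $U$ be a lane and $(h_m)$ a cascade.
\begin{enumerate}
\item For every small $s_0>0$ and all large $l$, the function $h_l$ has a real inverse branch $u_l+\varrho_l\iota_l$ on a fixed neighbourhood of $s_0$, with $|\iota_l|\le1$ and $\iota_l'\asymp1$.
\item If $m$ is large and $u_m\partial_sU<0$, then $g_\tau=U_\tau\circ h_m$ has a saddle-node at a parameter $\tau^*$. The point $U_{\tau^*}(0)$ is incoming, all real points near $0$ are outgoing, and $U_{\tau^*}^{-1}(0)$ is small and positive.
\item The parameter $\tau^*$ is a holomorphic function of $U$ on a neighbourhood independent of $m$. As $m\to\infty$ it converges uniformly to the root of $U_\tau(0)=0$.
\end{enumerate}
\end{lemm}
\begin{proof}
For (1), solve $x\sqrt{q_l(x)}=\sqrt{s-h_l(u_l)}$.

Let $\tau_m$ solve $U_\tau(0)=u_m$, and evaluate the derivatives of $U$ at $(\tau_m,0)$. Put
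\begin{equation}\label{resc}
\gamma=\frac{\varrho_m^2}{q_m(0)\partial_sU},\qquad u=u_m+\gamma X,\qquad\tau=\tau_m+\frac{\gamma c}{\partial_\tau U}.
\end{equation}
In these coordinates $g_\tau$ converges to $Q_c$ and $U_\tau(0)$ converges to $c$. The convergence is locally uniform, also for complex perturbations of $U$. So there is a saddle-node near $(c,X)=(\frac14,\frac12)$, and it attracts $U_{\tau^*}(0)$ monotonically. This gives (3), and $U_{\tau^*}(0)=u_m+O(\varrho_m^2)$, which gives the last assertion of (2).

To the right of the saddle-node the rescaled map is increasing and convex as long as $|u-u_m|\le\varrho_m/C$. The image of this interval has $u$-length bounded below. It contains $u=0$, whose coordinate $X=-u_m/\gamma$ is large and positive. So the points near $0$ are outgoing.
\end{proof}

Apply Proposition~\ref{passage} in (2), with $x^-=U_{\tau^*}(0)$ and $x^+=0$. Let $\cY$ be a list with distinguished member $U$. It also carries the finitely many $h_m$ that will be used. Define $\Pi_n\cY$ by substituting $\rho=\rho_{g,n}(\tau)$ for $\tau$ in all members, and adding $g_\rho^{m_n}\circ U_\rho$ as the new distinguished member. We call $\Pi$ a \emph{passage}, and the member $U_\rho$ its \emph{record}. On a neighbourhood of the given list,
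\begin{equation}\label{Pi}
\Pi_n=\Pi_\infty+n^{-2}\dot\Pi+O(n^{-3}),
\end{equation}
where $\Pi_\infty$ and $\dot\Pi$ are holomorphic operators. At the given list, the distinguished member of $\Pi_\infty\cY$ is again a lane.

Put $\Pi[t]=\Pi_\infty+t\dot\Pi$. In $\Pi[t]\cY$ all members but the distinguished one are frozen, and previously frozen members are unchanged. The record has $t$-derivative $\xi_g\,\partial_\tau U\ne0$.

\subsection{Gates}
A finite list of real maps $E^i_\tau(z)$, defined on open subsets of $\D_r\times\C^2$, is \emph{realizable at $a$} if there are real functions $a_\nu(\tau)$ converging to the constant $a$, and integers $n_{\nu,i}$, such that
\[f^{n_{\nu,i}}_{a_\nu(\tau)}\longrightarrow E^i_\tau\quad\text{locally uniformly, for every }i.\]
An infinite collection is realizable if its finite sublists are. Realizability is preserved by adding $f_a$, by composition and by real substitutions of $\tau$. By a diagonal argument it is preserved by limits.

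\begin{defi}
A \emph{pre-gate} at $a\in(-2-\delta_0,-2+\delta_0)$ consists of a real function $\Phi$ of two variables, a real curve $\Psi$ in $\C^2$, a lane $U$, and a collection $\cE\ni f_a$ of maps independent of $\tau$, stable under composition. We require that $\cE\cup\{\Psi\circ U_\tau\circ\Phi\}$ be realizable at $a$.

A \emph{return} is a function $\Phi\circ E\circ\Psi$ with $E\in\cE$. An \emph{exit} is a real univalent map $e:\D\to\C$ such that $E\circ\Psi\circ e=\hat\Gamma$ for some $E\in\cE$ and some horizontal disc $\Gamma$. Its \emph{size} is $|e'(0)|$.
\end{defi}

If a list $(W^i)$ is generated by $U$ and some returns, then the maps $\Psi\circ W^i_\tau\circ\Phi$ are realizable together with $\cE$. Indeed, for $h=\Phi E\Psi$ we have $\Psi W'hW\Phi=(\Psi W'\Phi)E(\Psi W\Phi)$.

Composing an exit with the map $\psi$ of Lemma~\ref{leaves}(1) gives a new exit, its \emph{prolongation towards $\ell$ by the factor $r$}. By Koebe's theorem, the derivative of the new exit is $\asymp r\,e'(0)$ on all of $\D$.

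Put $L=20/\kappa$. A closed set $\cC\subset[-1,1]$ containing $0$ is \emph{thick} if the components of $[-1,1]\setminus\cC$, called gaps, satisfy
\[\operatorname{dist}(G,0)\ge L|G|,\qquad\operatorname{dist}(G,G')\ge L\min(|G|,|G'|)\quad(G\ne G').\]

\begin{defi}
A \emph{gate of scale $\eps$} is a pre-gate with the following two properties.
\begin{enumerate}
\item[(G1)] There are real $\bar x,d,d'$ with $|\bar x|+2|d|\le\frac14$ and $\eps\le|d|,|d'|\le1$ such that on $\D_2^2$
\[\bigl|\Phi\bigl(\bar x+dX,\ell_0(\bar x+dX)+d'Y\bigr)-X^2-Y\bigr|\le10^{-3}.\]
The critical value of $\Phi$ along $\ell_0$ is $0$.
\item[(G2)] There is a thick set $\cC$ such that, for every $u\in\cC$, some exit of size at least $\eps^3$ has its image in $D(u,\eps)$.
\end{enumerate}
\end{defi}

Assume (G1). Call a horizontal disc \emph{central} if $\|\Gamma-\ell_0\|\le|d'|/100$. Then $\Phi\circ\hat\Gamma$ has a unique critical point $x(\Gamma)$ in $D(\bar x,|d|)$. It is real and lies in $D(\bar x,|d|/100)$. The second derivative there is positive and $\asymp d^{-2}$. The critical value $k(\Gamma)$ is the minimum on the real diameter of $D(\bar x,|d|)$. Since $\partial_Y\Phi$ is close to $1$, the function $k$ is $2/|d'|$-Lipschitz. For the same reason, Lemma~\ref{leaves}(2) gives, for each central leaf $\ell$ and $0<\rho\le1$, a leaf $\ell'$ with
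\begin{equation}\label{perfect}
\|\ell'-\ell\|\le\rho|d'|/2,\qquad\kappa\rho\le|k(\ell')-k(\ell)|\le\rho,
\end{equation}
the second property holding as soon as $\ell'$ is central.

Let $r\le10^{-3}$. A real map $V$ on $\D_{4r}$ is \emph{$r$-straight} if, for some real $D$ with $0<|D|r<\frac1{10}$,
\[\|V'/D-1\|<\tfrac1{10},\qquad|V(0)|<\kappa|D|r/10 .\]
The next statement is a form of Newhouse's gap lemma.

\begin{lemm}\label{gap}
For every gate and every $r$-straight $V$ there is a leaf $\ell$ with $\|\ell-\ell_0\|\le r|d'|$, $\frac45\kappa r\le|k(\ell)|\le\frac65r$ and $V(k(\ell))\in\cC$.
\end{lemm}
\begin{proof}
By \eqref{perfect}, start with a leaf whose critical value satisfies $\kappa r\le|k_1|\le r$. Suppose that $V(k_j)$ lies in a gap $G_j$. Apply \eqref{perfect} with $\rho_j=2|G_j|/(\kappa|D|)$. The new value $V(k_{j+1})$ is outside $G_j$, at distance at most $2.2|G_j|/\kappa$ from $V(k_j)$. So either it is in $\cC$, or it is in a gap with $|G_{j+1}|\le0.11|G_j|$.

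Since $|G_1|\le|V(k_1)|/L\le1.2|Dk_1|/L$, we have $\sum\rho_j\le|k_1|/5$. Hence all the leaves are central, and the sequence stops at, or converges to, a leaf as required.
\end{proof}

\begin{lemm}\label{casc}
Suppose that a pre-gate satisfies {\rm(G1)} and has exits whose images omit $0$ and shrink to $0$ from both sides. Then its returns include a cascade.
\end{lemm}
\begin{proof}
Prolong each of these exits towards $\ell_0$ by a factor equal to its size $r$. We get exits $e_m$ of size $\asymp r^2$, and discs $\Gamma_m$ with $k(\Gamma_m)=O(r^{20})$. Take $h_m=\Phi\circ\hat\Gamma_m\circ e_m^{-1}$, $u_m=e_m(x(\Gamma_m))$, and let $\varrho_m$ be a small fixed multiple of $r^2$.
\end{proof}

\subsection{Examples near the Chebyshev map}\label{cheb}
A real map $g$ close to $Q_{-2}^2$ on $\D_3$ has a fixed point $\beta\approx2$. It also has a fixed point $\alpha\approx2\cos\frac{2\pi}5$, with multiplier close to $-4$.

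\begin{lemm}\label{thick}
There are a neighbourhood $\cV$ of $Q^2_{-2}$, a Jordan domain $\Delta\supset[-\frac32,\frac32]$, and real Cantor sets $\Lambda_g\ni\alpha$, depending in a Lipschitz way on the real map $g\in\cV$, such that:
\begin{enumerate}
\item $\varphi^{-1}(\Lambda_g)\cap[-1,1]$ is thick whenever $\varphi$ is real and nearly affine, has small image, and $\varphi(0)=\alpha$.
\item For $u\in\Lambda_g$ and $0<r\le1$, some iterate of $g$ has a real inverse branch $\chi$ on $\Delta$ with $u\in\chi(\Delta)$ and $\chi'\asymp r$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $q=4^j\ge100L$. In the coordinate $X=2\cos\pi\theta$, the inverse branches of $Q_{-2}^{2j}$ are affine maps of $(0,1)$ onto the intervals $(i/q,(i+1)/q)$. Let $\Delta$ correspond to the disc with diameter $[\frac1{2q},1-\frac1{2q}]$. The branches with $1\le i\le q-2$ send $\overline\Delta$ to disjoint subsets of $\Delta$. Their limit set has first-level pieces of length at least $1/(2q)$, separated by gaps of length at most $4/q^2$. The point $\theta=\frac25$ is fixed by one branch and is at distance at least $1/(3q)$ from these gaps. By self-similarity, both inequalities defining thickness hold with $q/12$ in place of $L$.

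The branches persist for $g$ near $Q_{-2}^2$, and all their compositions have distortion close to $1$. Let $\Lambda_g$ be their limit set. Its point with a given address is a bounded holomorphic function of $g$.
\end{proof}

Call $g\in\cV$ \emph{leaky} if $g^2$ has a real inverse branch sending a neighbourhood of $\beta$ into $\Delta$. This is an open condition. It holds for $G_c=Q_{c_1}\circ Q_{c_0}\in\cV$ when $c_1<-\beta$, because $G_c=-\beta$ then has a simple root near $\sqrt2$.

\begin{lemm}\label{models}
Arbitrarily close to $(-2,-2)$ there are parameters $c^*$ of each of the types
\begin{enumerate}
\item[(i)] $c_0^*=c_1^*$; in this case put $\mathbf v=(1,1)$,
\item[(ii)] $c_1^*<-\beta$ and $G_{c^*}(0)<\beta$; in this case put $\mathbf v=(1,0)$,
\end{enumerate}
with the following property. An iterate $g_\tau$ of $G_{c^*+\tau\mathbf v}$ has a saddle-node at $\tau=0$, for which $g_0(0)$ is incoming and all points of $[\frac14,1]$ are outgoing. Moreover $g_0''(0)\ne0$.
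\end{lemm}
\begin{proof}
At $(-2,-2)$ one computes
\[15\,d(\beta-G_c(0))=56\,dc_0-16\,dc_1,\qquad15\,d(\beta+c_1)=-4\,dc_0+14\,dc_1 .\]
Let $z_i\nearrow\beta$ be the backward orbit of $\alpha$ under the branch fixing $\beta$. It converges uniformly for complex $c$. So for large $i$ we can solve $G_c(0)=z_i$, transversally in the direction $\mathbf v$, either on the diagonal or with $\beta+c_1$ slightly negative.

Move this solution by $\tau\mathbf v$. Then $U_\tau(s)=G^i(Q_{c_1}(s+c_0))-\alpha$ is a lane. The branch $\chi$ fixing $\alpha$ contracts a fixed Jordan domain $\Delta_0\supset[-\frac32,\frac32]$. The functions $h_m(u)=(G^m(\alpha+u))^2$, near $u_m=\chi^m(0)-\alpha$, form a cascade. They depend on $\tau$. But when $\tau$ varies by $O(\varrho_m^2)$, the point $u_m$ moves by $o(\varrho_m^2)$ and $h_m''(u_m)$ changes by a factor $1+o(1)$. So the proof of Lemma~\ref{loop}(2) applies unchanged.

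The loop $U\circ h_m$ is conjugate to $g=G^{m+i+1}$ near $0$. This map is a double cover from a small disc onto $\Delta_0$, and its real fold opens towards $\alpha>0$. It has only two fixed points, which merge at the saddle-node. So all points of $[\frac14,1]$ are outgoing.
\end{proof}

In either case let $F^*_\tau=H_{c_1}\circ H_{c_0}$, with $c=c^*+\tau\mathbf v$. For $F$ close to $F^*$, apply Proposition~\ref{passage} to the iterate $\tilde F$ which corresponds to $g$, with $x^-=g_0(0)$. For the model, $\Phi_{\tilde F}\circ\tilde F_0=\varphi(x^2+y)$ with $\varphi(0)=0\ne\varphi'(0)$. Fix a small $\vartheta>0$ and put $\varsigma=\varphi'(0)\vartheta^2$. From now on we write $\tau_F=\tau_{\tilde F}$ and
\begin{equation}\label{norm}
\Phi_F=\varsigma^{-1}\Phi_{\tilde F}\circ\tilde F_{\tau_F},\qquad\Psi_F(u)=\Psi_{\tilde F}(\varsigma u).
\end{equation}
Then $\Phi_{F^*}(\vartheta X,\vartheta^2Y)$ is $10^{-4}$-close to $X^2+Y$ on $\D_3^2$. The map $\Psi_F(\Phi_F+\tau)$ is a limit of iterates of $F$, at parameters tending to $\tau_F$. Small translations of $\Phi_F$ and of the variable $u$ can be absorbed in $\tau$.

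We fix a parameter of type (ii) with $G_{c^*}\in\cV$, and take $x^+=\alpha$. We choose $\vartheta$ so small that Lemma~\ref{thick}(1) applies to the first coordinate of $\Psi_{F^*}$ and to nearby maps. The functions $h_m^*=\Phi_{F^*}\circ(F_0^*)^m\circ\Psi_{F^*}$, near the points corresponding to $\chi^m(0)$, form a cascade for large $m$. This cascade and the lane $s+\tau$ constitute the \emph{swallow model}.

Type (i) serves to start the construction.

\begin{prop}\label{first}
If $\delta$ is smaller than an absolute constant, there is a pre-gate which is a gate of scale $\eps$ for every small $\eps$, and whose returns include a cascade.
\end{prop}
\begin{proof}
Take a parameter $(a^*,a^*)$ of type (i) with $|a^*+2|<\delta_0/2$. Let $x^+$ be the fixed point of the branch $\psi_+$ of $Q_{a^*}^p$. These choices do not depend on the family. For small $\delta$, formula \eqref{norm} applied to $F_\tau=f^2_{a^*+\tau}$ gives a pre-gate with lane $U_\tau(s)=s+\tau$. After a translation of $\Phi$ it satisfies (G1). A fixed high power of $\psi_+$ gives an exit with image near $0$.

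The prolongations of this exit shrink to the points of a real Cantor set. Translate $u$ and $\tau$ so that $0$ is accumulated by this set from both sides. Lemma~\ref{casc} gives a cascade $(h_m)$. It remains to produce a thick set.

Fix a small $\eta>0$ and let $I=[-2-\eta,-2-\eta/100]$. Take $m$ large with $u_m<0$, and read $g=h_m+\tau$ in the coordinates \eqref{resc}. For $c\in I$ the map $g^2$ is in $\cV$ and is leaky. Let $z_i(c)\searrow\beta$ be the backward orbit of the point $u=0$ under the increasing branch. Along it $g'\ge3$, so $\partial_cz_i\in[-\frac12,0]$ by induction. The point $y(c)=g(U_\tau(0))$ is $C^1$-close to $c^2+c$. Hence $\partial_c(y-z_i)\le-2$. At the right end of $I$ we have $0<y-\beta<3\eta/100$, so $0<z_i-y<\eta/5$ for some $i$. Therefore $y-z_i$ has a simple zero inside $I$. With the origin of $\tau$ moved there, $g^{i+1}\circ U_\tau$ is a lane.

Apply Lemma~\ref{loop}(2) to this lane, with an index so large that $\tau^*$ still corresponds to a point of $I$. Put $V=U_{\tau^*}$, and from now on $g=V\circ h_m$. Let $\alpha$ be the fixed point of $g^2$ considered above. The number $V^{-1}(\alpha)$ is small and positive. By Lemma~\ref{loop}(1), some $V\circ h_l$ takes the value $\alpha$ at a regular point which is close enough to $0$ to be outgoing. Use this point as $x^+$ and let $n\to\infty$ in Proposition~\ref{passage}. Following the limit map by $V\circ h_l$, we obtain a lane centred at $u=\alpha$. It is generated together with the frozen map $V$.

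Add $\Psi\circ V\circ\Phi$ to $\cE$. Real inverse branches of $g$ now send exits to exits. Pull back a small exit near $0$, first to a neighbourhood of $\beta$, and then into $\Delta$ by leakiness. Recentre and rescale $u$ at $\alpha$. Lemma~\ref{thick} gives (G2) for all small $\eps$. As $\cC$ accumulates at $0$ from both sides, Lemma~\ref{casc} gives a cascade for the new pre-gate.
\end{proof}

\section{Tuning and renormalization Theorems \ref{thC} and \ref{thD}}

\subsection{Tuning by passage times}
This subsection is one-dimensional. Put $A(r)=\{\kappa r/2\le|k|\le2r\}$. We first build a frozen map which depends on each of $J$ successive passages.

\begin{lemm}\label{block}
Let $\cY_0$ consist of a lane and a cascade, and let $J\ge1$. There are successive passages $\Pi^1,\dots,\Pi^J$, a radius $r$, and a holomorphic operator $\cY\mapsto(V_\cY,U_\cY)$ defined near $\cY_J=\Pi^J_\infty\cdots\Pi^1_\infty\cY_0$, such that:
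\begin{enumerate}
\item For real $\cY$, the pair $(V_\cY,U_\cY)$ is generated by $\cY$ and $V_\cY$ is frozen. At $\cY_J$, the map $V_\cY$ is $r$-straight and $U_\cY$ is a lane.
\item Let $v(t,k)=V_{\cY(t)}(k)$, where $\cY(t)=\Pi^J[t_J]\cdots\Pi^1[t_1]\cY_0$. Then $\partial_{t_j}v(0,k)\ne0$ for all $k\in A(r)$ and all $j$.
\end{enumerate}
\end{lemm}
\begin{proof}
Choose any $J$ successive passages by Lemma~\ref{loop}. Let $U$ be the distinguished member of $\cY(t)$ and let $V^1,\dots,V^J$ be the records. The record $V^j$ depends only on $t_1,\dots,t_j$, and $\partial_{t_j}V^j\ne0$. Also $(V^j)^{-1}(0)$ is small and positive at $t=0$.

For large $l_1,\dots,l_J$, use Lemma~\ref{loop}(1) to define
\[w_{J+1}=0,\qquad w_j(t)=(V^j\circ h_{l_j})^{-1}(w_{j+1}(t)).\]
The chain rule gives $dw_1=\sum_j\pi_j\,d_tV^j$ with $\pi_j\asymp\varrho_{l_1}\cdots\varrho_{l_j}$. In $\partial_{t_i}w_1(0)$ the terms with $j<i$ vanish. The term $j=i$ dominates the others if $l_2,\dots,l_J$ are large. Fix these indices and write $l=l_1$, $w=w_1$. Then $\partial_{t_i}w(0)\ne0$ for all $i$, and $w\to0$ as $l\to\infty$.

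Use $\mu=U_\tau(0)$ as parameter in place of $\tau$, and write $U=\tilde U(t,\mu,s)$. Thus $\tilde U(t,\mu,0)=\mu$. Put $\tilde v(t,k)=\tilde U(t,w(t),k)$ and $\mu_l=w(0)$. Up to the unit factor $\partial_\mu\tilde U$, the derivative $\partial_{t_i}\tilde v(0,k)$ equals
\begin{equation}\label{slope}
S_i(\mu_l,k)+\partial_{t_i}w(0),\qquad S_i=\bigl(\partial_{t_i}\tilde U/\partial_\mu\tilde U\bigr)\big|_{t=0}.
\end{equation}
The germ $S_i$ does not depend on $l$, and it vanishes for $k=0$. If $S_i\equiv0$, then \eqref{slope} never vanishes.

Otherwise $S_i=\mu^e(\varphi(k)+O(\mu))$ for some integer $e\ge0$, with $\varphi\not\equiv0$ and $\varphi(0)=0$. Divide \eqref{slope} by $\max(|\mu_l|^e,|\partial_{t_i}w(0)|)$. Along a subsequence it converges uniformly to a nontrivial linear combination of $\varphi$ and $1$, which is not identically zero. Take one subsequence for all $i$. Choose $r$ so small that these limits have no zero in $A(r)$ and that $\tilde U(0,0,\cdot)$ is $r$-straight. Then fix a large $l$ in the subsequence. Now $\tilde v(0,\cdot)$ is $r$-straight and $\tilde v$ satisfies (2).

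At $t=0$, after a translation of $\tau$, the map
\[\hat U=V^J\circ h_{l_J}\circ\dots\circ V^1\circ h_{l_1}\circ U\]
is a lane. Apply to it one more passage, with $n=\infty$ and with a very large index $m$. Let $U_\cY$ be the new distinguished member and let $V_\cY=U_{\tau^*}$. By Lemma~\ref{loop}(3), as $m\to\infty$ the parameter $\tau^*(t)$ converges, on a fixed complex neighbourhood of $t=0$, to the root of $\hat U_\tau(0)=0$. This root is given by $\mu=w(t)$. So $v$ converges to $\tilde v$ with its derivatives, and a large $m$ will do.
\end{proof}

\begin{theorem}\label{thC}
Let $U^*$ be a lane, let $(h_m^*)$ be a cascade and let $N,M\ge1$. There are radii $r_1,\dots,r_N$, an integer $m_0$ and a neighbourhood $\cN$ of $(U^*,h_1^*,\dots,h^*_{m_0})$ such that the following holds for all small $\eps$, with uniform constants.

To each real $\cX\in\cN$ are attached, in a Lipschitz way, $r_i$-straight maps $\bar V_i$ and a lane $\bar U$, whose first derivatives are $\asymp1$. Call a real pair $(k_i,u_i)$ a \emph{target} if $k_i\in A(r_i)$ and $|u_i-\bar V_i(k_i)|\le3\eps$.
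\begin{enumerate}
\item For all targets $(k_i,u_i)_{1\le i\le N}$, there is a list $(V_1,\dots,V_N,U)$ generated by $\cX$, with $V_i$ frozen, which is $O(\eps^{1/(N+1)})$-close to $(\bar V_1,\dots,\bar V_N,\bar U)$ and satisfies
\[|V_i(k_i)-u_i|\le\eps^M\qquad(1\le i\le N).\]
\item Suppose that only $u_N$ varies, in a segment $I$ with $|I|\ge\eps^M$. Then the lists can be chosen so that $V_1,\dots,V_{N-1}$ do not vary and $U$ varies by $O(|I|)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $J$ large in terms of $N$ and $M$. Apply Lemma~\ref{block} $N$ times, each time to the lane produced before. This gives $N$ blocks of passages. Performing all passages with $n=\infty$ defines holomorphic operators $\cX\mapsto V_i^\infty$ and $\cX\mapsto\bar U$. We translate the final $\tau$ so that $\bar U_0(0)=0$. Put
\[\bar V_i=V_i^\infty+\eps^{1/(i+1)}\,\partial_{t_1}v(0,\cdot),\]
where $v$ is the function of Lemma~\ref{block}(2) for the $i$-th block. This map is $r_i$-straight if $\cN$ and $\eps$ are small.

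Consider the $i$-th block. If $\cY$ is the list reached after $j$ of its passages, let $v_j(\cY)$ be the value at $k_i$ of the frozen output obtained by performing the remaining passages with $n=\infty$. By \eqref{Pi},
\begin{equation}\label{step}
v_j(\Pi_n^j\cY)=v_{j-1}(\cY)+s_j(\cY)\,n^{-2}+O(n^{-3}).
\end{equation}
Here $s_j(\cY)$ is close to $\partial_{t_j}v(0,k_i)$. So it is bounded away from $0$ and has a definite sign $\varsigma_j$. Put $\varsigma_{J+1}=1$. Say that a segment $I$, possibly a point, is \emph{within $\rho$ at step $j$} if $0<\varsigma_{j+1}(u-v_j)\le\rho$ for all $u\in I$.

\smallskip
\emph{Claim. If $I$ is within a small $\rho$ at step $j-1$, there is $n$ with $n^{-2}\le C\rho$ for which $I$ is within $|I|+C\rho^{3/2}$ at step $j$.}
\smallskip

Indeed, consider the sequence \eqref{step} for $n\ge(C\rho)^{-1/2}$. It starts strictly on one side of $I$ and converges to a point strictly on the other side. Its increments are $O(\rho^{3/2})$. So on each side of $I$ it has a term at distance $O(\rho^{3/2})$ from $I$. Take the term on the side prescribed by $\varsigma_{j+1}$.

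We treat the blocks in order. Assume that all passages in each block $i'<i$ have $n^{-2}=O(\eps^{1/(i'+1)})$. Then in block $i$ we have $v_0=V_i^\infty(k_i)+O(\eps^{1/i})$. By the definition of $\bar V_i$, the point $u_i$ is within $C\eps^{1/(i+1)}$ at step $0$. Each use of the Claim replaces $\rho$ by $C\rho^{3/2}\le\rho^{5/4}$. After $J$ steps $\rho\le\eps^M$. All the passages used have $n^{-2}=O(\eps^{1/(i+1)})$. This proves (1).

For (2), apply the Claim in the last block to the whole segment $I$, until $\rho\le2|I|$. Each of these steps, except possibly the last one, still replaces $\rho$ by at most $\rho^{5/4}$. Then continue with the point $u_N$. Only these later passages depend on $u_N$, and they have $n^{-2}=O(|I|)$.
\end{proof}

\subsection{Multi-renormalization}\label{multi}
Fix a lane and a cascade, integers $N\ge1$ and $M\ge11$, and the objects of Theorem~\ref{thC}. A gate is \emph{modelled} on these data if it comes with returns $h_1,\dots,h_{m_0}$ such that $\cX=(U,h_1,\dots,h_{m_0})\in\cN$. Below, all estimates are uniform over modelled gates, and $o(1)$ refers to the scale $\eps\to0$.

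A \emph{station of index $i$} is a leaf $\ell_i$ together with an exit $e_i$ of size at least $\eps^3$, such that
\[\|\ell_i-\ell_0\|<2r_i|d'|,\quad\tfrac23\kappa r_i<|k(\ell_i)|<\tfrac32r_i,\quad e_i(\D)\subset D\bigl(\bar V_i(k(\ell_i)),2\eps\bigr).\]
Stations of each index $1\le i\le N$ exist by Lemma~\ref{gap} and (G2). For the index $0$ we take the leaf $\ell_0$, an exit $e_0$ given by (G2) at $u=0$, and $\bar V_0=\bar U_0$.

Let $1\le N'\le N+1$ and $c_1,\dots,c_{N'-1}\in\R$. In this subsection indices are taken modulo $N'$. Prolong $e_i$ towards $\ell_{i+1}$ by the factor $\eps$. We get an exit $\tilde e_i$ and a disc $\Gamma_{i+1}$ with $\|\Gamma_{i+1}-\ell_{i+1}\|\le\eps^{20}$. Put
\[x_i=x(\Gamma_i),\quad k_i=k(\Gamma_i),\quad\sigma_i=\tilde e_i'(x_{i+1}),\quad q_i=\tfrac12(\bar V_i\circ\Phi\circ\hat\Gamma_i)''(x_i).\]
Then $C^{-1}\eps^4\le|\sigma_i|\le C\eps^2$ and $q_i\asymp d^{-2}$. As in \cite[Theorem D]{Be}, let $(\gamma_i)$ be the nonzero real solution of $q_i\gamma_i^2=\sigma_i\gamma_{i+1}$. Its moduli are $|\gamma_i|=\prod_{j\ge0}|\sigma_{i+j}/q_{i+j}|^{2^{-j-1}}$. Let $\gamma'=q_0\gamma_0^2/\partial_y(\bar V_0\circ\Phi)(\hat\Gamma_0(x_0))$. We have
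\begin{equation}\label{sizes}
C^{-1}\eps^4d^2\le|\gamma_i|\le C\eps^2d^2,\qquad C^{-1}\eps^{11}\le|\gamma'|\le C\eps^4|d'|.
\end{equation}
Define a chart, and targets $(k_i,u_i)$ for $1\le i<N'$, by
\[\phi(X,Y)=\bigl(x_0+\gamma_0X,\ \Gamma_0(x_0+\gamma_0X)+\gamma'Y\bigr),\qquad u_i=\tilde e_i(x_{i+1}+\gamma_{i+1}c_i).\]

Complete these by arbitrary targets for the remaining indices. Let $(V_1,\dots,V_N,U)$ be given by Theorem~\ref{thC}. Define $\tau(c)$ by $U_{\tau(c)}(k_0)=\tilde e_0(x_1+\gamma_1c)$, and put $V_0=U_{\tau(c)}$. The maps
\begin{equation}\label{Z}
Z_i=\hat\Gamma_{i+1}\circ\tilde e_i^{-1}\circ V_i\circ\Phi
\end{equation}
have the form $E\circ\Psi\circ V_i\circ\Phi$ with $E\in\cE$. So they are realizable, with $c$ as parameter, together with $\cE$ and all the maps $\Psi\circ V_j\circ\Phi$.

\begin{theorem}\label{thD}
On every fixed polydisc in $(c,X,Y)$,
\[F_c:=\phi^{-1}\circ Z_{N'-1}\circ\dots\circ Z_0\circ\phi=H_{c_{N'-1}}\circ\dots\circ H_{c_1}\circ H_c+o(1).\]
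The second coordinate of $F_c$ is zero. For fixed $V_1,\dots,V_{N'-1}$, the family $F$ is an $O(\eps^{-10})$-Lipschitz function of $U$.
\end{theorem}
\begin{proof}
By \eqref{sizes}, $\gamma_i=o(d)$ and $|\sigma_i\gamma_{i+1}|\ge C^{-1}\eps^{10}\gg\eps^M$. Also $V_i-\bar V_i=o(1)$. With $c_0=c$, Taylor's formula gives for bounded $X$
\[V_i\circ\Phi\circ\hat\Gamma_i(x_i+\gamma_iX)=\tilde e_i(x_{i+1}+\gamma_{i+1}c_i)+\sigma_i\gamma_{i+1}\bigl(X^2+o(1)\bigr).\]
By Koebe's theorem, the preimage of this point under $\tilde e_i$ is $x_{i+1}+\gamma_{i+1}(Q_{c_i}(X)+o(1))$. For $i=0$ and the point $\phi(X,Y)$, the choice of $\gamma'$ replaces $X^2$ by $X^2+Y$. The last map $Z_{N'-1}$ takes its values in the graph of $\Gamma_0$. Finally, $V_0$ is a Lipschitz function of $U$, and the rescaling divides its variation by $\sigma_0\gamma_1$.
\end{proof}

\subsection{From a swallow to a new gate}
Take $N'=2$, $c=c_0^*+\tau$ and $c_1=c_1^*$, where $c^*$ is the parameter of the swallow model of \S\ref{cheb}. Then $F=F^*+o(1)$, so \eqref{norm} applies to $F$.

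\begin{prop}\label{regen}
Let $\eps$ be small and let $0<\eps'\le\eps^{12}$.
\begin{enumerate}
\item After translations, $\Phi_F\circ\phi^{-1}$ and $\phi\circ\Psi_F$ define a gate of scale $\eps'$ at $a$, with lane $s+\tau$ and with $(x_0,\vartheta\gamma_0,\vartheta^2\gamma')$ in place of $(\bar x,d,d')$. For each fixed $m$, its return $\Phi_F\circ F_{\tau_F}^m\circ\Psi_F$ is $h_m^*+o(1)$.
\item These returns, the new critical values $k(\ell)$, and the points of the new thick set in $[-\frac12,\frac12]$ are uniformly Lipschitz functions of $F$. The critical points $x(\ell)$ are the same as for the old gate.
\item Let $Z$ be a map independent of $\tau$, realizable together with $\phi\circ F\circ\phi^{-1}$. There are parameters $a'_\nu\to a$ such that $Z$ is a limit of iterates of $f_{a'_\nu}$, and there are gates of scale $\eps'$ at $a_\nu'$. These gates have the same lane, thick set and numbers $\bar x,d,d'$ as the gate in {\rm(1)}. Their functions $\Phi$ and their returns converge to those in {\rm(1)}.
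\end{enumerate}
\end{prop}
\begin{proof}
(1) Limits of realizable maps are realizable. So we have a pre-gate, whose collection $\cE$ is generated by $f_a$ and $\phi\circ F_{\tau_F}\circ\phi^{-1}$. Subtract from $\Phi_F$ its critical value on $\ell_0$, which is $o(1)$. Since $\|\Gamma_0-\ell_0\|=o(\gamma')$, property (G1) follows from \eqref{sizes}.

Write $F_{\tau_F}(X,0)=(g(X),0)$. The map $g$ is in $\cV$ and is leaky. The curve $\Psi_F$ lies in $\{Y=0\}$. Translate $u$ by $o(1)$ so that $\Psi_F(0)=(\alpha,0)$. By Lemma~\ref{thick}, $\Psi_F$ pulls $\Lambda_g$ back to a thick set. The assertion about returns follows by continuity. It remains to find the exits.

The map $g$ is the rescaled composition of the two maps $\tilde e_i^{-1}\circ V_i\circ\Phi\circ\hat\Gamma_i$. Each is a double cover onto $\D$, because $\tilde e_i(\D)$ is small and contains the critical value. So $g$ is a proper map onto the rescaled disc $\D$. As in the model, its critical values are real and less than $\beta$. Since $\tilde e_i'\asymp\sigma_i$ on $\D$, we have $g(X)\asymp X^4$ and $g'(X)\asymp X^3$ for large real $X$ in its domain. Hence there is a constant $R_0$ with
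\begin{equation}\label{far}
g(X)\ge X^2\quad\text{and}\quad0<g'(X)\le g(X)\qquad\text{for }X\ge R_0 .
\end{equation}

Consider the univalent map $(\psi_{\pm,\Gamma_0}-x_0)/\gamma_0$, with the sign that makes its real trace positive. Its centre $X_0$ and its derivative are $\asymp1/\gamma_0$. Pull it back repeatedly by the increasing branch of $g$. This is possible because the successive images are simply connected and meet $\R$ only to the right of $\beta$. By \eqref{far}, while the centre stays above $R_0$, the derivative is divided in total by at most $X_0^{1+1/2+1/4+\cdots}=X_0^2$. A bounded number of further steps brings the centre as close to $\beta$ as we wish. The image omits $\beta$, so by Koebe's theorem the image of $\D_{3/4}$ is close to $\beta$ too.

Prolong once, and use leakiness. We obtain a real univalent map $e_*:\D\to\Delta$ with $|e_*'(0)|\ge C^{-1}|\gamma_0|\ge C^{-1}\eps^6$, such that a map of $\cE$ sends $\phi(e_*,0)$ to a horizontal disc. Compose $e_*$ with the branches of Lemma~\ref{thick}(2), for $r=\eps'/C$, and then with $\Psi_F^{-1}$. For each point $u$ of the thick set this gives an exit with image in $D(u,\eps'/2)$ and size at least $C^{-1}\eps^6\eps'\ge\eps'^2$. This proves (G2).

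(2) The Lipschitz bounds follow from Proposition~\ref{passage} and Lemma~\ref{thick}, as $\phi$ does not depend on $F$. By \eqref{Z}, the new function $\Phi$ is a function of the old one. This function has nonzero derivative, because the new $\partial_y\Phi$ does not vanish. So the critical points on a leaf coincide.

(3) Let $a_\nu(\tau)$ realize $Z$ and $\phi\circ F\circ\phi^{-1}$, and let $F^\nu_\tau=\phi^{-1}\circ f^{n_\nu}_{a_\nu(\tau)}\circ\phi\to F_\tau$. Apply \eqref{norm} to $F^\nu$, and put $a_\nu'=a_\nu(\tau_{F^\nu})$. This gives pre-gates at $a'_\nu$, with $\cE$ the set of iterates of $f_{a'_\nu}$. Their maps $\Phi$, $\Psi$ and their returns converge to those in (1). After a translation of $\Phi$ tending to $0$, they satisfy (G1).

By compactness, finitely many of the exits constructed above suffice for (G2). For each of them and for large $\nu$, the perturbed image contains a graph over $\D_{0.9}$. One more application of $T_+$ turns this graph into a horizontal disc. The size is divided by a constant, so it remains above $\eps'^3$.
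\end{proof}

\section{Proof of Theorems \ref{thA} and \ref{thB}}
By Proposition~\ref{reduction}, we may work with a $\delta$-H\'enon-like family.

\subsection{Proof of Theorem \ref{thA}}
Take the gate of Proposition~\ref{first}. It is modelled on its own lane and cascade, and its scale $\eps$ is as small as we wish. Apply Theorem~\ref{thD} with $N'=N$. Replace $\phi(X,Y)$ by $\phi(X,\eta Y)$ with $\eta$ small, so that the dependence on $Y$ becomes negligible. For small $\eps$, the resulting family is $\delta^*/2$-close on $\D_{2R}^3$ to the one in the statement.

By realizability, it is a limit of families $\phi^{-1}\circ f^{n_\nu}_{a_\nu(c)}\circ\phi$. The $c$-derivative of such a family is a multiple of $a_\nu'(c)$. For no $c\in[-R,R]$ does the $c$-derivative of the limit vanish identically. Hence, for large $\nu$, the real function $P=a_\nu$ has no critical point on $[-R,R]$. \qed

\subsection{Chains of boxes}
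Apply Theorem~\ref{thC} to the swallow model, with $N=13$ and $M=600$. A \emph{marked gate} is a gate modelled on these data, together with a station of index $2$.

Marked gates of arbitrarily small scale exist. Indeed, apply Proposition~\ref{regen}(1) to the gate of Proposition~\ref{first}, modelled on itself, and then use Lemma~\ref{gap}.

For a central leaf $\ell$ and $\eta\le\eps^2$, put
\[B(\ell,\eta)=\{(x,y)\in\C^2:\ |x-x(\ell)|<\eta,\ |y-\ell(x)|<\eta^2\}.\]
By (G1), we have $|\Phi-k(\ell)|\le C\eps^{-2}\eta^2$ on this box.

\begin{prop}\label{induction}
There is $\eps_0>0$ with the following property. Consider a marked gate at $a$, of scale $\eps\le\eps_0$, with leaf $\ell$. Put $\eps'=\eps^{(5/4)^{12}}$. Then there are $a'$ arbitrarily close to $a$, a marked gate at $a'$ of scale $\eps'$ whose leaf satisfies $\|\ell'-\ell_0\|\le\eps$, and $n\ge1$, such that
\[f^n_{a'}\bigl(\overline{B(\ell,\eps^{20})}\bigr)\subset B(\ell',\eps\,\eps'^{20}).\]
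\end{prop}
\begin{proof}
Note that $\eps^{15}\le\eps'\le\eps^{14}$. The indices $0$ and $1$ are used as in Proposition~\ref{regen}, to build the next gate. The indices $2,\dots,13$ carry the boxes. Choose stations $(\ell_i,e_i)$, the one of index $2$ being the given one. Put $\eta_2=\eps^{20}$ and $\eta_{i+1}=\eta_i^{5/4}$, so that $\eta_{14}=\eps'^{20}$. For $i\geq2$ let $k_i=k(\ell_i)$.

For $2\le i\le12$, prolong $e_i$ towards $\ell_{i+1}$ by the factor $\eta_{i+1}^{1/5}$. We get an exit $\tilde e_i$ and a disc $\Gamma_{i+1}$ with $\|\Gamma_{i+1}-\ell_{i+1}\|\le\eta_{i+1}^4$. Put $u_i=\tilde e_i(x(\ell_{i+1}))$.

The last target must aim at the marked leaf of the next gate, which itself depends on that target. Theorem~\ref{thC}(2) removes this circularity. Replace $e_{13}$ by any prolongation by the factor $\eps'^3$, and let $I$ be the closure of its real trace. Then $\eps^M\le|I|\le\eps'^3$. As $u_{13}$ varies in $I$, Theorems~\ref{thC}(2) and~\ref{thD} show that $F$ varies by $O(\eps^{-10}\eps'^3)=O(\eps'^2)$. For each $u_{13}\in I$, Proposition~\ref{regen}(1) gives a gate of scale $\eps'$, modelled on the swallow model.

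Choose one value of $u_{13}$. Apply Lemma~\ref{gap} to the corresponding new gate and its map $\bar V_2$. Let $\ell_{14}$ be the leaf obtained. By Proposition~\ref{regen}(2), for every other value in $I$ the new point $\bar V_2(k(\ell_{14}))$ is $O(\eps'^2)$-close to the new thick set. So $\ell_{14}$ belongs to a station of index $2$ of the new gate, \emph{for every} $u_{13}\in I$. Its critical point $x(\ell_{14})$ does not depend on $u_{13}$. We can now define $\tilde e_{13}$, $\Gamma_{14}$ and $u_{13}\in I$ by the same rule as for $i\le12$.

Consider the list given by Theorem~\ref{thC}(2) for these targets. Define $Z_i$ by \eqref{Z} for $2\le i\le13$. Since $\eps^M\le\eta_i^2$, on the closure of $B(\ell_i,\eta_i)$ we have
\[|V_i\circ\Phi-u_i|\le C\eps^{-2}\eta_i^2=C\eps^{-2}\eta_{i+1}^{8/5}.\]
For $i\le12$ we have $|\tilde e_i'|\ge C^{-1}\eps^3\eta_{i+1}^{1/5}$ and $\eta_{i+1}^{2/5}\le\eps^8$. For $i=13$ we have $|\tilde e_i'|\ge C^{-1}\eps^3\eps'^3\eta_{14}^{1/5}$ and $\eta_{14}^{2/5}=\eps'^8$. In both cases, by Koebe's theorem, $Z_i$ is defined on the closed box, and its first coordinate is within $C\eps^3\eta_{i+1}$ of $x(\ell_{i+1})$. Its image lies in the graph of $\Gamma_{i+1}$. Therefore
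\[Z_i\bigl(\overline{B(\ell_i,\eta_i)}\bigr)\subset B(\ell_{i+1},\eps\,\eta_{i+1}).\]

Apply Proposition~\ref{regen}(3) to $Z=Z_{13}\circ\dots\circ Z_2$. Take $a'=a'_\nu$ with $\nu$ large, and let $\ell'$ be the continuation of $\ell_{14}$. The gate at $a'$ is still modelled on the swallow model. Its point $\bar V_2(k(\ell'))$ is within $\eps'$ of the thick set, so $\ell'$ belongs to a station of index $2$. The inclusion for $Z$ persists. The bound on $\|\ell'-\ell_0\|$ follows from \eqref{sizes}.
\end{proof}

\subsection{Proof of Theorem \ref{thB} and Corollary \ref{cor}}
Iterate Proposition~\ref{induction}. We get parameters $a_j$, scales $\eps_j\to0$, leaves $\ell^j$, boxes $B_j=B(\ell^j,\eps_j^{20})$ and integers $n_j\ge1$ such that
\begin{equation}\label{chain}
f_a^{n_j}(\overline{B_j})\subset B_{j+1}^\flat:=B(\ell^{j+1},\eps_j\eps_{j+1}^{20})\subset B_{j+1}
\end{equation}
at $a=a_{j+1}$. The boxes are fixed subsets of $\C^2$, so \eqref{chain} holds for $a$ in a neighbourhood of $a_{j+1}$. Choose each parameter so close to the previous one that $(a_j)$ converges to a parameter $a$ at which \eqref{chain} holds for all $j$.

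Each $B_j$ is biholomorphic to a bidisc, and all its iterates stay in $\D_{10}^2$. By the Schwarz lemma, all iterates of $B_{j+1}^\flat$ have diameter $O(\eps_j)$. So the orbit of $B_1$ is bounded and its diameters tend to $0$. Along a subsequence, the boxes $B_j$ shrink to a real point $z_\infty$ of the graph of $\ell_0$, with $|x|\le\frac14$. This point is not periodic.

Return to the original diffeomorphism $f$ through the chart of Proposition~\ref{reduction}. The renormalized map is a fixed iterate of $f$, so these properties hold for $f$ as well. Let $W$ be the real trace of $B_1$, and let $N_j$ be times such that $f^{N_j}\to z_\infty$ on $B_1$. Suppose that $z$ and $f^m(z)$ both lie in $W$, with $m\ge1$. Applying $f^{N_j}$ gives $f^m(z_\infty)=z_\infty$, a contradiction. So the iterates of $W$ are pairwise disjoint. This proves Theorem~\ref{thB}.

By Example~\ref{henon}, this applies to $f=h_{a\,b}$ for each $b$ with $0<|b|<1$. The complex box $B_1$ has a bounded orbit, so it lies in a component $\Omega$ of the interior of the set of points with bounded forward orbit. This is a Fatou component, and it meets $\R^2$. By normality and the identity theorem, $f^{N_j}\to z_\infty$ on all of $\Omega$. The same argument as for $W$ shows that $f^m(\Omega)\cap\Omega=\emptyset$ for every $m\ge1$. This proves Corollary~\ref{cor}. \qed

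\end{document}
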